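\documentclass[a4paper]{article}
\usepackage{a4,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\setm}{\setminus}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\DeclareMathOperator{\capp}{cap}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Wiener criterion for higher powers of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract}
We study boundary regularity for $(-\Delta)^s$, $0<s<n/2$, in arbitrary open
subsets of $\R^n$. Divergence of the Wiener integral is shown to be necessary
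for regularity for every $s$. It is sufficient for every $s$ if and only if
$n\le7$. For $n\ge8$ we prove sufficiency, with a decay estimate, in a range
strictly larger than that of weighted positivity, and disprove it on an explicit
interval of orders. In particular, the criterion fails for $\Delta^2$ in $\R^8$,
which was the last undecided polyharmonic case. For each $n\ge8$, two intervals
of noninteger orders remain open.}

\section{Introduction}

Let $n\ge2$ and $0<s<n/2$, and let $\Om\subset\R^n$ be an arbitrary open set.
Denote by $H$ the completion of $C_0^\infty(\R^n)$ in the norm
$\|u\|_H=\|(-\Delta)^{s/2}u\|_{L^2}$, and by $H_0(\Om)$ the closure of
$C_0^\infty(\Om)$ in $H$. All these functions are real. We consider the problem
\begin{equation}\label{eq-DP}
(-\Delta)^su=f\quad\text{in }\Om,\qquad u\in H_0(\Om).
\end{equation}
As in Maz$'$ya~\cite{Maz02} and Eilertsen~\cite{Eil}, a point
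$x_0\in\partial\Om$ is called \emph{regular} if
$u(x)\to0$ as $\Om\ni x\to x_0$, for every $f\in C_0^\infty(\Om)$.
The question is whether regularity is equivalent to the \emph{Wiener condition}
\begin{equation}\label{eq-W}
\int_0^1\frac{\capp(F_r)}{r^{n-2s}}\,\frac{dr}{r}=\infty,
\qquad F_r=\overline{B(x_0,r)}\setm\Om,
\end{equation}
where
$\capp(K)=\inf\{\|v\|_H^2: v\in C_0^\infty(\R^n),\ v\ge1\text{ on }K\}$.
If this is so for all $\Om$ and $x_0$, we say that the \emph{Wiener criterion
holds}. Bj\"orn~\cite{Bjo} proved such a criterion for $0<s<1$, with a condenser
capacity comparable to $\capp(F_r)$.

Our answer involves the following two numbers, where $\psi=\Ga'/\Ga$:
\begin{align*}
D(n,s)&=\psi(\tfrac n2)+\psi(1)-\psi(s)-\psi(\tfrac n2-s),\\
\kappa(n,s)&=\frac{\Ga(\frac n2)\,\Ga(2s-1)}{\Ga(s)\,\Ga(\frac n2+s-1)},\qquad s>1.
\end{align*}

\begin{thm}\label{thm-main}
Let $n\ge2$ and $0<s<n/2$.
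\begin{enumerate}
\item Every regular boundary point satisfies~\eqref{eq-W}.
\item There is $\eps_n>0$, depending only on $n$, such that if
$D(n,s)>-\eps_n$, then every boundary point satisfying~\eqref{eq-W} is regular.
\item If $s>1$ and $\kappa(n,s)\le\frac12$, then some bounded connected open set
has an irregular boundary point satisfying~\eqref{eq-W}. If
$\kappa(n,s)<\frac12$, the solution can moreover be unbounded near this point.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor-main}
\begin{enumerate}
\item The Wiener criterion holds for all $s\in(0,n/2)$ if and only if $n\le7$.
\item For an integer $s=m<n/2$, it holds if and only if $m=1$, $n\le7$ or
$n\le2m+2$. In particular, it fails for $\Delta^2$ in $\R^8$.
\item It holds whenever $s\le1$ or $s\ge\frac n2-1$. Given $\eps>0$, it fails for
all $s\in[1+\eps,\frac n2-1-\eps]$ when $n$ is sufficiently large.
\end{enumerate}
\end{cor}

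In the range of Theorem~\ref{thm-main}\,(b) we show more precisely that
\begin{equation}\label{eq-decay}
\sup_{\Om\cap B(x_0,\rho/2)}|u|\le
C\bigl(R^{s-n/2}\|u\|_H+R^{2s}\|f\|_\infty\bigr)
\exp\biggl(-c\int_\rho^R\frac{\capp(F_r)}{r^{n-2s}}\,\frac{dr}{r}\biggr)
\end{equation}
for bounded $f$ and $0<\rho\le R$, see Proposition~\ref{prop-decay}.
Theorem~\ref{thm-main} therefore also applies to the equation $(-\Delta)^sv=0$
with smooth exterior data $g\in H$ such that $(-\Delta)^sg$ is bounded. For (b),
take $u=v-g$. For (a) and (c), subtract from $u$ the Riesz potential of $f$.

The case $s=1$ goes back to Wiener~\cite{Wie}. For $s<1$, the criterion also
belongs to Riesz potential theory, see Landkof~\cite{Lan}. It was extended to
nonlinear nonlocal equations by Kim--Lee--Lee~\cite{KLL}, see also
Bj\"orn--Bj\"orn--Kim~\cite{BBK}. These theories depend on the comparison
principle, which is lost for $s>1$.

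The known substitute is Maz$'$ya's \emph{weighted positivity}
\begin{equation}\label{eq-pos}
\int_{\R^n}|x|^{2s-n}\,w\,(-\Delta)^sw\,dx\ge0,\qquad
w\in C_0^\infty(\R^n\setm\{0\}).
\end{equation}
Using it, Maz$'$ya~\cite{Maz02} obtained the criterion for $s=2$, $n=5,6,7$, and
for integers $s=m\ge3$ with $n=2m+1,2m+2$. Eilertsen~\cite{Eil} proved weighted
positivity and the sufficiency of~\eqref{eq-W} for $s\notin(1,\frac n2-1)$. He
also showed that~\eqref{eq-pos} fails on an interval of orders when $n\ge8$.
We shall see that~\eqref{eq-pos} holds exactly when $D(n,s)\ge0$. For each
$n\ge8$, part~(b) of Theorem~\ref{thm-main} thus includes orders without weighted
positivity. Part~(a) appears to be new for all noninteger $s>1$, and for all
integers outside Maz$'$ya's range.

Very recently, Li~\cite{Li} constructed unbounded solutions near a point
satisfying~\eqref{eq-W}, for $s=2$, $n\ge9$, and for integers $s=m\ge3$ with
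$n\ge2m+3$. This answered Maz$'$ya's question about sufficiency in all
polyharmonic cases but $(m,n)=(2,8)$. The constant $\kappa$ and the idea of
removing perforated concentric spheres appear in~\cite{Li}, and our proof of
part~(c) follows that scheme. What is added here are the noninteger orders and
the critical case $\kappa=\frac12$, in which the perforation is refined from one
sphere to the next. Note that $\kappa(8,2)=\frac12$.

Parts (a) and (b) both come from Proposition~\ref{prop-key}. Its proof shows that
the form in~\eqref{eq-pos} can be coercive on solutions even when it is
indefinite. This happens if the complement of $\Om$ has small capacity at all
small scales, and also if the form is only slightly indefinite.

Theorem~\ref{thm-main} does not decide every pair $(n,s)$. For $n\ge8$, it leaves
one interval of noninteger orders on each side of $\{s:\kappa(n,s)\le\frac12\}$.
Their lengths tend to zero as $n\to\infty$, by Corollary~\ref{cor-main}\,(c). We
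expect that for $s>1$ the criterion holds exactly when $\kappa(n,s)>\frac12$, but
have not proved this. Nor do we decide whether all solutions of~\eqref{eq-DP}
with $f\in C_0^\infty(\Om)$ are bounded when $(n,s)=(8,2)$.

\section{Capacities, symbols and a weighted estimate}\label{sect-weight}

We write $L=(-\Delta)^s$, $\delta=\frac n2-s$ and $B_r=B(0,r)$. The unit sphere
is $S$, with normalized surface measure $\sigma$. Unless otherwise stated,
$C,c>0$ depend only on $n$ and $s$, and $X\simeq Y$ means $cX\le Y\le CX$.

The operator $L$ maps $H$ isometrically onto its dual $H^*$. Off the diagonal,
its kernel is a multiple of $|x-y|^{-n-2s}$. Its inverse $I$ is convolution with
a positive multiple of $|x|^{-2\delta}$. For $f\in H^*$, the solution
of~\eqref{eq-DP} is the orthogonal projection of $If$ onto $H_0(\Om)$. A function
$w\in H$ is continuous near any point near which $Lw$ is bounded. If $Lw=0$ in
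$B(y,r)$, then $w$ is smooth there, and pairing $Lw$ with the kernel of $I$, cut
off near $y$, gives
\begin{equation}\label{eq-interior}
|w(y)|\le Cr^{-\delta}\|w\|_H.
\end{equation}

Through $x=e^t\omega$, we identify $\R^n\setm\{0\}$ with the cylinder
$Z=\R\times S$, and put $(U,V)=\int_ZUV\,d\sigma\,dt$. Let $U_\ell$ be the
projection of $U$ onto the spherical harmonics of degree $\ell$, and
$\widehat U_\ell(\tau)$ its Fourier transform in $t$. The Sobolev space
$X^\alpha=H^\alpha(Z)$ is normed by
\[
\|U\|_\alpha^2=\frac1{2\pi}\sum_{\ell=0}^\infty\int_\R
\La^{2\alpha}\|\widehat U_\ell(\tau)\|_{L^2(\sigma)}^2\,d\tau,
\qquad \La=(1+\tau^2+\ell^2)^{1/2}.
\]
Functions with $n$ bounded derivatives on $Z$ are multipliers on $X^\alpha$ for
$|\alpha|\le n$, and every element of $X^{2n}$ is such a function. Fix an even
$\chi\in C_0^\infty(-1,1)$ with $\int\chi^2\,dt=1$, and set
$\chi_a(t)=\chi(t-a)$. Plancherel's theorem and Peetre's inequality give
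\begin{equation}\label{eq-loc}
\int_\R\|\chi_aU\|_\alpha^2\,da\simeq\|U\|_\alpha^2,\qquad|\alpha|\le2n.
\end{equation}

Let $Y$ be a spherical harmonic of degree $\ell$. The formula for the Fourier
transform of $|x|^\lambda Y$, see Stein--Weiss~\cite[Chapter~IV.4]{SW}, yields
$I(|x|^{\lambda-2s}Y)=G_\ell(\lambda)|x|^\lambda Y$ for $-2\delta<\re\lambda<0$,
where
\begin{equation}\label{eq-G}
G_\ell(\lambda)=4^{-s}\,
\frac{\Ga\bigl(\frac{\ell-\lambda}2\bigr)\,\Ga\bigl(\delta+\frac{\ell+\lambda}2\bigr)}
{\Ga\bigl(s+\frac{\ell-\lambda}2\bigr)\,\Ga\bigl(s+\delta+\frac{\ell+\lambda}2\bigr)}.
\end{equation}
These functions are holomorphic for $-2\delta<\re\lambda<1$, except that $G_0$
has a simple pole at $0$. We write its residue as $-A$, so that $A>0$.

By the \emph{charge} of $w\in H$ we mean the distribution $\nu=|x|^{2s}Lw$ on
$Z$. Since $C_0^\infty(\R^n\setm\{0\})$ is dense in $H$, the function
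$e^{\delta t}w$ arises from $e^{\delta t}\nu$ through the Fourier multiplier
$G_\ell(-\delta+i\tau)$. This multiplier is positive and, by Stirling's formula,
comparable to $\La^{-2s}$. Hence
\begin{equation}\label{eq-norms}
\|w\|_H\simeq\|e^{\delta t}w\|_s\simeq\|e^{\delta t}\nu\|_{-s}.
\end{equation}

Fix $\eta\in C_0^\infty(B_3)$ with $0\le\eta\le1$ and $\eta=1$ on $B_2$, and let
$\eta_a(x)=\eta(e^{-a}x)$. By~\eqref{eq-norms}, the $\eta_a$ are uniformly
bounded multipliers on $H$. By density, $(1-\eta_a)v\to v$ as $a\to-\infty$ for
every $v\in H$, and so
\begin{equation}\label{eq-point}
\bigcap_{r>0}H_0(\Om\cup B_r)=H_0(\Om).
\end{equation}

We use one result about capacities. For compact $K\subset\R^n$,
\begin{equation}\label{eq-trunc}
\inf\{\|\zeta\|_H^2:\zeta\in C_0^\infty(\R^n),\ \zeta=1\text{ near }K\}
\le C\capp(K).
\end{equation}
The corresponding inequality for the inhomogeneous norm is Corollary~3.3.4 in
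Adams--Hedberg~\cite{AH}. It implies~\eqref{eq-trunc} for $K\subset B_1$ after
multiplication by $\eta$, and in general by scaling. Put
\[
\gamma(a)=e^{-2\delta a}\capp(\overline{B_{e^a}}\setm\Om).
\]
Then $\gamma\le C$, and for $x_0=0$ condition~\eqref{eq-W} reads
$\int_{-\infty}^0\gamma\,da=\infty$.

\begin{lem}\label{lem-cap}
If $\chi_a\mu\in X^{-s}$ vanishes in $\Om\setm\{0\}$, then
\[
\|\chi_a\mu\|_{-2n}\le C\gamma(a+1)^{1/2}\|\chi_a\mu\|_{-s}.
\]
\end{lem}

\begin{proof}
Let $\zeta\in C_0^\infty(\R^n)$ equal $1$ near $\overline{B_{e^{a+1}}}\setm\Om$.
Fix $\tilde\chi\in C_0^\infty(\R)$ with $\tilde\chi=1$ on $[-1,1]$. For smooth
$\Psi\in X^{2n}$ we have
$(\chi_a\mu,\Psi)=(\chi_a\mu,\tilde\chi_a\zeta\Psi)$, and \eqref{eq-norms} gives
$\|\tilde\chi_a\zeta\Psi\|_s\le Ce^{-\delta a}\|\zeta\|_H\|\Psi\|_{2n}$.
Now minimize over $\zeta$, using~\eqref{eq-trunc}.
\end{proof}

The form in~\eqref{eq-pos} is governed by $q_\ell(\tau)=\re G_\ell(i\tau)$. As
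the residue of $G_0$ is real, $q_0$ extends continuously to $\tau=0$, and each
$q_\ell$ is jointly continuous in $\tau$ and $s$. Note also that
\begin{equation}\label{eq-D-easy}
D(n,s)>0\quad\text{if }\min\{s,\delta\}\le1,
\end{equation}
because $\psi$ is increasing.

\begin{lem}\label{lem-symbol}
We have $\La^{2s}q_\ell(\tau)\to1$ as $\La\to\infty$, locally uniformly in $s$.
If $D(n,s)\ge0$, then
\begin{equation}\label{eq-q}
\La^{2s}q_\ell(\tau)\ge c(1-\La^{-2})\quad\text{for all $\ell$ and $\tau$}.
\end{equation}
If $D(n,s)<0$, then $q_0(0)<0$.
\end{lem}

\begin{proof}
With $z=\frac12(\ell+i\tau)$, formula~\eqref{eq-G} becomes
$G_\ell(i\tau)=4^{-s}|\Ga(z)/\Ga(s+z)|^2g(z)$, where
\[
g(z)=\frac{\Ga(s+z)\Ga(\delta+z)}{\Ga(z)\Ga(s+\delta+z)}
=\prod_{k=0}^\infty\frac{(z+k)(z+k+s+\delta)}{(z+k+s)(z+k+\delta)}.
\]
By Stirling's formula, $g(z)\to1$ as $z\to\infty$ in $\re z\ge0$, and the first
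claim follows.

Fix $y>0$ and let $p(\xi)=\arctan(y/\xi)$, $p(0)=\pi/2$. This function is
decreasing and convex on $[0,\infty)$. An argument of $g(iy)$ is
\[
\theta(y)=\sum_{k=0}^\infty
\bigl(p(k)-p(k+s)-p(k+\delta)+p(k+s+\delta)\bigr)>0.
\]
We show that if $D(n,s)\ge0$, then
\begin{equation}\label{eq-phase}
\tfrac\pi2-\theta(y)>0\text{ for all }y>0,\quad\text{and}\quad
\tfrac\pi2-\theta(y)\ge cy^3\text{ for small }y.
\end{equation}
If $s\le1$, then $\sum_k(p(k)-p(k+s))\le\sum_k(p(k)-p(k+1))=\pi/2$. Thus
$\frac\pi2-\theta(y)\ge p(\delta)-p(s+\delta)$, which gives~\eqref{eq-phase}.
The case $\delta\le1$ is symmetric.

Let therefore $s,\delta>1$ and $N=s+\delta-1$. Shifting the index in the first
and last terms of the series, we get
\begin{equation}\label{eq-theta}
\tfrac\pi2-\theta(y)=p(N)-\int_0^{s-1}\!\!\int_0^{\delta-1}
\sum_{k=0}^\infty p''(k+1+\beta+\beta')\,d\beta\,d\beta'.
\end{equation}
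Here $p''(\xi)=2y\xi^{-3}E(\xi)$, where $E(\xi)=(1+y^2/\xi^2)^{-2}$ is
increasing. Set $\Sigma(b)=\sum_k2(b+k)^{-3}$. The function
\[
b^2\Sigma(b)=\int_0^\infty xe^{-x}\,\frac{x/b}{1-e^{-x/b}}\,dx
\]
is decreasing in $b$. Consequently, the probability measure with masses
$2(b+k)^{-3}/\Sigma(b)$ at the points $b+k$ assigns mass at most $b^2/\xi^2$ to
$(\xi,\infty)$, for every $\xi\ge b$. Since $E$ is increasing, it follows for
$1\le b\le N$ that
\[
\frac1{y\Sigma(b)}\sum_{k=0}^\infty p''(b+k)
\le\int_b^\infty E(\xi)\frac{2b^2}{\xi^3}\,d\xi
=\frac{b^2}{b^2+y^2}\le\frac{N^2}{N^2+y^2}.
\]
Moreover,
\[
\int_0^{s-1}\!\!\int_0^{\delta-1}\Sigma(1+\beta+\beta')\,d\beta\,d\beta'
=\psi(s)+\psi(\delta)-\psi(1)-\psi(N)=\frac1N-D(n,s).
\]
For $D(n,s)\ge0$, we conclude from~\eqref{eq-theta} that
\[
\tfrac\pi2-\theta(y)\ge\arctan\frac yN-\frac{Ny}{N^2+y^2},
\]
and \eqref{eq-phase} follows. Whatever the sign of $D(n,s)$, the same formulas
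show that $\frac\pi2-\theta(y)=D(n,s)y+O(y^3)$ as $y\to0$.

Now $|G_0(i\tau)|\simeq1/|\tau|$ for small $\tau$. Together
with~\eqref{eq-D-easy}, this proves the last claim of the lemma. For
$D(n,s)\ge0$, it shows that $q_0(\tau)\ge c\tau^2$ near $0$, while
$q_0(\tau)>0$ for all $\tau\ne0$. The minimum principle for the harmonic function
$\re g$ in the right half-plane then gives $q_\ell>0$ for $\ell\ge1$. In view of
the first claim, \eqref{eq-q} follows by compactness.
\end{proof}

We next split off the part of a function which corresponds to the pole of $G_0$.
For $w\in H$ with charge $\nu$, let
\begin{equation}\label{eq-split}
m=\chi^2*\nu_0,\qquad M(t)=A\int_t^\infty m(t')\,dt',\qquad W=w-M.
\end{equation}
By~\eqref{eq-norms}, $e^{\delta t}m\in L^2(\R)$ and
\begin{equation}\label{eq-far}
|M(0)|+\|m\|_{L^2(-1,\infty)}\le C\|w\|_H.
\end{equation}
Put $T_\ell=G_\ell$ for $\ell\ge1$, and
$T_0(\lambda)=G_0(\lambda)+A\lambda^{-1}\int_\R\chi(t)^2e^{-\lambda t}\,dt$.
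Finally, let
\[
Q(\nu)=\frac1{2\pi}\sum_{\ell=0}^\infty\int_\R
q_\ell(\tau)\|\widehat\nu_\ell(\tau)\|_{L^2(\sigma)}^2\,d\tau.
\]

\begin{lem}\label{lem-split}
\begin{enumerate}
\item If $\nu\in X^{-s}$, then $\widehat W_\ell=T_\ell(i\tau)\widehat\nu_\ell$ and
$\|W\|_s+\|M'\|_n\le C\|\nu\|_{-s}$.
\item If $Lw$ is bounded near $0$, then $\nu\in X^{-s}$ and
$(\nu,w)=w(0)^2/(2A)+Q(\nu)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The function $e^{\delta t}W$ arises from $e^{\delta t}\nu$ through the
multiplier $T_\ell(-\delta+i\tau)$. The $T_\ell$ are holomorphic and
$O(\La^{-2s})$ in the closed strip $-\delta\le\re\lambda\le0$, where
$\tau=\operatorname{Im}\lambda$. By Cauchy's theorem, the two boundary lines
define the same operator on $C_0^\infty(Z)$. By density, they do so on
$X^{-s}\cap e^{-\delta t}X^{-s}$. The bound for $M'=-Am$ is clear.

(b) Here $\nu=O(e^{2st})$ as $t\to-\infty$. In view of~\eqref{eq-norms},
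$e^{\beta t}\nu\in X^{-s}$ for all $\beta$ near $0$, so all the pairings below
make sense. Since $\chi$ is even, $\re T_0(i\tau)=q_0(\tau)$ and hence
$(\nu,W)=Q(\nu)$. Next,
\[
M(t)=A\int_\R\Xi(t'-t)\nu_0(t')\,dt',\quad\text{where }
\Xi(t)=\int_{-\infty}^t\chi^2 \text{ and } \Xi(t)+\Xi(-t)=1.
\]
Symmetrization gives $(\nu,M)=\frac A2(\int\nu_0)^2=M(-\infty)^2/(2A)$. Finally,
$M(-\infty)=w(0)$, because $w$ is continuous at $0$ and $W\in L^2(Z)$.
\end{proof}

\begin{remark}
Lemmas~\ref{lem-symbol} and~\ref{lem-split} show that \eqref{eq-pos} holds if
$D(n,s)\ge0$. If $D(n,s)<0$, it fails for $w=\chi(\eps t)$ with small $\eps$.
Indeed, then $\widehat\nu_0=\widehat w_0/G_0(i\tau)$, and
$q_0(\tau)|G_0(i\tau)|^{-2}\le-c\tau^2$ near $\tau=0$.
\end{remark}

The following estimate is the main tool of the paper.

\begin{prop}\label{prop-key}
There are $\eps_n>0$ and $\gamma_0=\gamma_0(n,s)>0$ with the following property.
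Let $0\in\Om$, $w\in H_0(\Om)$ and $h\in L^\infty(B_1)$, with $Lw=h$ in
$\Om\cap B_1$. Assume that
\[
\text{\rm(i)}\quad\gamma(a)\le\gamma_0\text{ for all }a\le0,
\qquad\text{or}\qquad\text{\rm(ii)}\quad D(n,s)>-\eps_n.
\]
Then the charge $\nu$ of $w$ satisfies
\[
|w(0)|+\|\nu\|_{-s}\le C(\|w\|_H+\|h\|_\infty).
\]
\end{prop}

\begin{proof}
We may assume that $\|w\|_H+\|h\|_\infty=1$. Let $\tilde h=|x|^{2s}h$ in $B_1$
and $\tilde h=0$ elsewhere, and put $\mu=\nu-\tilde h$. Then
$\|\tilde h\|_0\le C$, and $\mu$ vanishes in $\Om\cap B_1$. For
$\phi\in C_0^\infty(-\infty,0)$ we have
$|x|^{-2\delta}\phi(t)w\in H_0(\Om\cap B_1)$, and so
\begin{equation}\label{eq-orth}
(\mu,\phi w)=0.
\end{equation}
Since $\mu$ vanishes near $t=-\infty$, this also holds for a fixed smooth $\phi$
with $\phi=1$ for $t\le-2$ and $\phi=0$ for $t\ge-1$. Thus
\[
(\nu,w)=(\nu,(1-\phi)w)+(\tilde h,\phi w).
\]
The first term is at most $C$, by~\eqref{eq-norms}. In the second we write
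$w=M+W$ and use $|M(t)|\le C+|t|^{1/2}\|M'\|_0$ and $|\tilde h|\le e^{2st}$.
Lemma~\ref{lem-split} then gives
\[
w(0)^2/(2A)+Q(\nu)\le C(1+\|\nu\|_{-s}).
\]
It therefore suffices to prove that
\begin{equation}\label{eq-coercive}
Q(\nu)\ge c\|\nu\|_{-s}^2-C.
\end{equation}

\emph{Case} (i). By the first part of Lemma~\ref{lem-symbol},
$Q(\nu)\ge\frac12\|\nu\|_{-s}^2-C\|\nu\|_{-2n}^2$. We estimate
$\|\mu\|_{-2n}$ by~\eqref{eq-loc}, using Lemma~\ref{lem-cap} for $a<-1$ and
\eqref{eq-norms} for $a\ge-1$. This yields
$\|\nu\|_{-2n}^2\le C\gamma_0\|\nu\|_{-s}^2+C$, and \eqref{eq-coercive} follows
if $\gamma_0$ is small.

\emph{Case} (ii). Let $[\nu]^2=\|\nu\|_{-s}^2-\|\nu\|_{-s-1}^2$. The weight
$(1-\La^{-2})\La^{-2s}$ of this seminorm vanishes only at $\ell=\tau=0$. We claim
that for every $s$,
\begin{equation}\label{eq-claim}
\|\nu\|_{-s}\le C([\nu]+1),
\end{equation}
with $C$ locally bounded in $s$. All the constants in the next paragraph are
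locally uniform in $s$, since $n$ derivatives suffice for every multiplier used
and the symbols depend continuously on $s$.

The maps taking $\nu$ to $\nu-m$, $W-T_0(0)m$ and $m'$ have smooth symbols which
vanish at $\ell=\tau=0$. Hence
\begin{equation}\label{eq-high}
\|\nu-m\|_{-s}+\|W-T_0(0)m\|_s+\|m'\|_n\le C[\nu].
\end{equation}
For $a\in\R$, consider the affine function
\[
l_a(t)=M(a)+T_0(0)m(a)-Am(a)(t-a)
\]
and the error $e(a)=\|\chi_a(\mu-m(a))\|_{-s}+\|\chi_a(w-l_a)\|_s$. We have
\begin{align*}
\mu-m(a)&=(\nu-m)-\tilde h+(m-m(a)),\\
w-l_a&=(W-T_0(0)m)+T_0(0)(m-m(a))-A\int_a^t(m(t')-m(a))\,dt'.
\end{align*}
On $(a-1,a+1)$, the $H^n$ norms of $m-m(a)$ and of its integral are bounded by
that of $m'$, up to a constant. So \eqref{eq-loc} and~\eqref{eq-high} give
\[
\int_\R e(a)^2\,da\le C([\nu]+1)^2.
\]
Now let $a<-1$ and $m(a)\ne0$, and put $N=\max_{|t-a|\le1}|l_a(t)|$. Then
$N\ge A|m(a)|$ and $\int\chi_a^2l_a^2\,dt\ge cN^2$. We
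apply~\eqref{eq-orth} with $\phi=\chi_a^2l_a$, and expand
$\mu=m(a)+(\mu-m(a))$ and $w=l_a+(w-l_a)$. The result is
\[
|m(a)|N^2\le C\bigl(|m(a)|Ne(a)+N^2e(a)+Ne(a)^2\bigr).
\]
Thus $|m(a)|\le C(e(a)+e(a)^2/|m(a)|)$, that is, $|m(a)|\le Ce(a)$. Together
with~\eqref{eq-far}, this shows that $\|m\|_0\le C([\nu]+1)$. The
claim~\eqref{eq-claim} now follows from~\eqref{eq-high}.

Suppose that $D(n,s_0)\ge0$. By Lemma~\ref{lem-symbol}, the function
$\La^{2s}q_\ell(\tau)$ is continuous in $s$, uniformly in $\ell$ and $\tau$.
Hence there is $c_0>0$ such that for every $\eps>0$ and all $s$ sufficiently
close to $s_0$,
\[
Q(\nu)\ge c_0[\nu]^2-\eps\|\nu\|_{-s}^2.
\]
By~\eqref{eq-claim}, the estimate~\eqref{eq-coercive} therefore holds for all $s$
in an open set containing $\{s:D(n,s)\ge0\}$, and this set depends only on $n$.
By~\eqref{eq-D-easy}, its complement in $(0,n/2)$ is compact. As $D(n,\cdot)$ is
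continuous and negative there, it is at most $-\eps_n$ there, for some
$\eps_n>0$.
\end{proof}

\section{Boundary regularity}\label{sect-reg}

From now on $x_0=0$. We begin with necessity, for which no restriction on $s$ is
needed.

\begin{proof}[Proof of Theorem~\ref{thm-main}\,{\rm(a)}]
Assume that \eqref{eq-W} fails. Let $b>1$ be large and $\eps>0$ small, to be
chosen in terms of $n$ and $s$. Regularity is invariant under dilations, which
translate $\gamma$. We may thus assume that
\[
\int_{-\infty}^{b+1}\gamma(a)\,da\le\eps.
\]
Since $\gamma(a)\le e^{2\delta}\gamma(a')$ for $a\le a'\le a+1$, we get
$\gamma(a)\le C\eps\le\gamma_0$ for $a\le1$. By the Sobolev inequality,
$B_2\setm\Om$ then has small Lebesgue measure. So there is
$f\in C_0^\infty(\Om\cap B_2\setm\overline{B_1})$ with $0\le f\le1$ and
$\int f\,dx\ge|B_1|$. It satisfies $\|f\|_{H^*}\le C$ and
$If(0)\ge c_1=c_1(n,s)>0$.

Let $u$ and $u_r$ solve~\eqref{eq-DP} in $\Om$ and $\Om\cup B_r$, respectively,
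where $0<r<1$. Then $\|u_r\|_H\le C$, and $u_r\to u$ in $H$ as $r\to0$,
by~\eqref{eq-point}. The distribution $\mu=|x|^{2s}(Lu_r-f)$ vanishes in
$\Om\cup B_r$. Proposition~\ref{prop-key}\,(i), applied in $\Om\cup B_r$ with
$h=0$, and \eqref{eq-norms} give
\[
\|\mu\|_{-s}+\|e^{\delta t}\mu\|_{-s}\le C.
\]

Fix $0\le\varphi\in C_0^\infty(B_1)$ with integral $1$, and let
$\varphi_\rho(x)=\rho^{-n}\varphi(x/\rho)$. On $Z$, the functions
$\Psi_\rho=|x|^{2\delta}I\varphi_\rho$ are translates of a single function with
bounded derivatives of all orders. Using Lemma~\ref{lem-cap} and~\eqref{eq-loc},
we obtain
\begin{align*}
\biggl|\int_{\R^n}(u_r-If)\varphi_\rho\,dx\biggr|
&=C|(\mu,\Psi_\rho)|\le C\int_\R\|\chi_a\mu\|_{-2n}\,da\\
&\le C\int_{-\infty}^b\gamma(a+1)^{1/2}\|\chi_a\mu\|_{-s}\,da
+C\int_b^\infty\|\chi_a\mu\|_{-s}\,da\\
&\le C(\eps^{1/2}+e^{-\delta b}).
\end{align*}
Choose $b$ and $\eps$ so that this is at most $c_1/2$. Letting first $r\to0$ and
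then $\rho\to0$ shows that
\[
\liminf_{\rho\to0}\int_{\R^n}u\varphi_\rho\,dx\ge c_1/2.
\]
As $u=0$ a.e.\ outside $\Om$, the origin is irregular.
\end{proof}

Theorem~\ref{thm-main}\,(b) is an immediate consequence of the next result. The
use of a differential inequality to get exponential decay goes back to Maz$'$ya,
see~\cite{Maz02}.

\begin{prop}\label{prop-decay}
Assume that $D(n,s)>-\eps_n$ and $0\in\partial\Om$. If $u$
satisfies~\eqref{eq-DP} with $f\in L^\infty(\Om)$, then \eqref{eq-decay} holds
for all $0<\rho\le R<\infty$.
\end{prop}

\begin{proof}
Let $k(b)=\min\{e^{2\delta b},e^{-2sb}\}$. For $v\in H+\R$, define
\[
N(v,a)^2=\int_\R k(b-a)\|\chi_bv\|_s^2\,db.
\]
Clearly $N(1,a)\le C$. By \eqref{eq-loc} and~\eqref{eq-norms},
\begin{equation}\label{eq-N}
e^{-\delta a}\|\eta_av\|_H\le CN(v,a),\qquad\text{and}\qquad
N(v,a)\le Ce^{-\delta a}\|v\|_H\quad\text{if }v\in H.
\end{equation}
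Put $J(a)=N(u,a)+e^{2sa}\|f\|_\infty$.

\emph{Step} 1. Fix $a$, and let $r=e^a$ and $v=\eta_au\in H_0(\Om)$. In
$\Om\cap B_{3r/2}$ we have $Lv=f-L((1-\eta_a)u)$. By the Cauchy--Schwarz
inequality, in this set
\[
|L((1-\eta_a)u)|\le C\int_{|x|>2r}\frac{|u(x)|}{|x|^{n+2s}}\,dx
\le Cr^{-2s}N(u,a).
\]
For $y\in\Om\cap B_{r/2}$, we apply Proposition~\ref{prop-key}\,(ii) to
$w(x)=v(y+rx)$. The norms $\|\cdot\|_\alpha$ are invariant under dilations of
$\R^n$, so by~\eqref{eq-N},
\begin{equation}\label{eq-sup}
|u(y)|+\bigl\||x|^{2s}(Lv)(y+x)\bigr\|_{-s}\le CJ(a).
\end{equation}
Letting $y\to0$ and using weak lower semicontinuity, we see that the charge $\nu$
of $v$ satisfies $\|\nu\|_{-s}\le CJ(a)$.

\emph{Step} 2. Write $v=M+W$ as in~\eqref{eq-split}, and let
$\Theta(b)=N(v-M(b),b)$. Then
\[
\Theta(b)^2\le C\int_\R k(b'-b)
\bigl(\|\chi_{b'}W\|_s^2+\|\chi_{b'}(M-M(b'))\|_s^2+|M(b')-M(b)|^2\bigr)\,db'.
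\]
Since $k$ decays exponentially, \eqref{eq-loc} and Lemma~\ref{lem-split}\,(a)
yield
\[
\int_\R\Theta(b)^2\,db\le C(\|W\|_s^2+\|M'\|_n^2)\le CJ(a)^2.
\]
As $\eta_bv\in H_0(\Om)$, the function $\eta_b(M(b)-v)$ is a limit in $H$ of test
functions which equal $M(b)$ on $\overline{B_{e^b}}\setm\Om$. Hence, by
\eqref{eq-N}, $\gamma(b)M(b)^2\le C\Theta(b)^2$. Since $\gamma\le C$, also
$\gamma(b)N(v,b)^2\le C\Theta(b)^2$.

The function $u-v$ vanishes for $t\le a$, and so
$N(u-v,b)\le Ce^{-s(a-b)}N(u,a)$ for $b\le a$. Combining these estimates gives
\begin{equation}\label{eq-Phi}
\Phi(a):=\int_{-\infty}^a\gamma(b)J(b)^2\,db\le CJ(a)^2
\quad\text{for all }a\in\R.
\end{equation}

\emph{Step} 3. By~\eqref{eq-Phi}, $\Phi'=\gamma J^2\ge c\gamma\Phi$ a.e.
Therefore
\[
\Phi(b')\le CJ(a)^2\exp\biggl(-c\int_{b'}^a\gamma\biggr)\quad\text{for }b'\le a.
\]
Take $a=\log R$ and $b=\log\rho$, and let $u^*=\sup_{\Om\cap B_{\rho/2}}|u|$.
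By~\eqref{eq-sup}, $u^*\le CJ(b')$ for every $b'\ge b$. If
$\int_b^a\gamma\le1$, we use this with $b'=a$. Otherwise we choose $b'$ with
$\int_b^{b'}\gamma=1$ and obtain $(u^*)^2\le C\Phi(b')$. In both cases
\[
u^*\le CJ(a)\exp\biggl(-c\int_b^a\gamma\biggr).
\]
It remains to estimate $J(a)$ by~\eqref{eq-N}.
\end{proof}

\section{Perforated spheres and irregular points}\label{sect-ex}

In this section $s>1$ and $\kappa=\kappa(n,s)$. Evaluating a beta integral and
using the duplication formula, one finds that
\begin{equation}\label{eq-kappa}
\kappa=\int_S|\omega_0-\omega|^{2s-n}\,d\sigma(\omega),\qquad\omega_0\in S.
\end{equation}
For compact $K\subset S$, the \emph{capacitary potential} $U_K$ is the element of
least norm in $\eta+H_0(\R^n\setm K)$. It satisfies $LU_K=0$ outside $K$.

For integer $s$, versions of the following two lemmas are due to Li~\cite{Li}.
The caps in the first one are so small that in the limit they prescribe the trace
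on $S$, but not the normal derivatives.

\begin{lem}\label{lem-sieve}
For every $\eps>0$ there is a finite union $K\ne S$ of closed spherical caps in
$S$ such that $|U_K(0)-1/\kappa|<\eps$ and $\capp(K)\ge c$, where $c>0$ is
independent of $\eps$.
\end{lem}

\begin{proof}
Since $2\delta<n-1$, we have $\sigma\in H^*$. The radial function
$V=I\sigma/\|\sigma\|_{H^*}^2$ equals $1$ on $S$, and $V(0)=1/\kappa$
by~\eqref{eq-kappa}. Moreover,
\begin{equation}\label{eq-V}
\langle V,v\rangle_H=\|V\|_H^2\langle\sigma,v\rangle\quad\text{for }v\in H.
\end{equation}

For small $r>0$ and $\omega\in S$, let $\sigma^\omega$ be the normalized
restriction of $\sigma$ to $S\cap\overline{B(\omega,r)}$. Then
$\|\sigma^\omega\|_{H^*}^2\le Cr^{-2\delta}$, and the average of $\sigma^\omega$
over $\omega$ is $\sigma$. Choose $N=\lceil r^{-2\delta-1}\rceil$ points
$\omega_i$ independently at random with law $\sigma$, and put
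$\sigma_r=N^{-1}\sum_i\sigma^{\omega_i}$. The expectation of
$\|\sigma_r-\sigma\|_{H^*}^2$ is at most $Cr^{-2\delta}/N\le Cr$. We can thus fix
the points so that $\sigma_r\to\sigma$ in $H^*$ as $r\to0$. Let
\[
K_r=S\cap\bigcup_{i=1}^N\overline{B(\omega_i,r)}.
\]
For small $r$ we have $\sigma(K_r)\le CNr^{n-1}\le Cr^{2s-2}<1$. Since $\sigma_r$
is a probability measure on $K_r$, also
$\capp(K_r)\ge\|\sigma_r\|_{H^*}^{-2}\ge c$.

Let $v\in C_0^\infty(\R^n)$ equal $1$ on $S$. Mollifying the characteristic
function of $\bigcup_iB(\omega_i,3r)$ at scale $r$, we get a function $\zeta$
which equals $1$ near $K_r$. The product $g=\zeta(1-v)$ is supported in a set of
measure at most $CNr^n$, and $|\nabla^jg|\le C_vr^{1-j}$ for $0\le j\le n$.
Interpolating between $j=0$ and $j=n$ gives
\[
\|g\|_H^2\le C_vNr^{n+2-2s}\le C_vr.
\]
As $v+g=1$ near $K_r$, it follows that
$\limsup_{r\to0}\|U_{K_r}\|_H\le\|v\|_H$. Now $V$ is a limit in $H$ of radial
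test functions. Their values on $S$ tend to $\langle\sigma,V\rangle=1$, so they
can be normalized to equal $1$ there. Hence
\[
\limsup_{r\to0}\|U_{K_r}\|_H\le\|V\|_H.
\]
On the other hand, $\langle\sigma_r,U_{K_r}\rangle=1$, and so
$\langle\sigma,U_{K_r}\rangle\to1$. By~\eqref{eq-V}, $U_{K_r}\to V$ in $H$.
Finally, \eqref{eq-interior} gives $U_{K_r}(0)\to V(0)$.
\end{proof}

\begin{lem}\label{lem-insert}
Let $G$ be open with $0\in G$, let $f\in C_0^\infty(G\setm\{0\})$, and let
$K\subset S$ be compact. If $u$ and $u_r$ solve~\eqref{eq-DP} in $G$ and
$G\setm rK$, respectively, then
\[
\|u_r-u\|_H\to0\quad\text{and}\quad u_r(0)\to(1-U_K(0))u(0),
\qquad\text{as }r\to0.
\]
\end{lem}

\begin{proof}
Let $\Pi_r$ and $\Pi$ be the orthogonal projections onto $H_0(r^{-1}G\setm K)$
and $H_0(\R^n\setm K)$. The first space lies in the second, and contains any
given function from $C_0^\infty(\R^n\setm K)$ when $r$ is small. Thus
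$\Pi_r\to\Pi$ strongly. Since $(1-\eta)u(r\,\cdot)$ lies in the range of $\Pi_r$,
\[
z_r:=(u-u_r)(r\,\cdot)=(1-\Pi_r)u(r\,\cdot)=(1-\Pi_r)\bigl(\eta\,u(r\,\cdot)\bigr).
\]
As $u$ is smooth near $0$, we have $\eta\,u(r\,\cdot)\to u(0)\eta$ in $H$, and
hence $z_r\to u(0)U_K$ in $H$. The first claim follows from
$\|u-u_r\|_H=r^\delta\|z_r\|_H$. The second follows from~\eqref{eq-interior},
since $Lz_r=0$ in $B_1$ for small $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}\,{\rm(c)}]
Put $\beta=1/\kappa-1\ge1$. Fix a nonzero
$0\le f\in C_0^\infty(B_2\setm\overline{B_1})$. As $R\to\infty$, the solution in
$B_R$ tends to $If$ in $H$, and by~\eqref{eq-interior} its value at $0$ tends to
$If(0)>0$. After multiplying $f$ by a positive constant, we thus have a ball
$\Om_0\supset B_2$ in which the solution $u_0$ satisfies $u_0(0)=1$.

By Lemma~\ref{lem-sieve}, there are compact sets $K_j\subsetneq S$,
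$j=1,2,\ldots$, with
\[
\capp(K_j)\ge c\quad\text{and}\quad U_{K_j}(0)-1>\beta(1-2^{-j-1}).
\]
We choose radii $r_j$ and points $x_j$ inductively. Let $u_j$ denote the solution
in $\Om_j=\Om_{j-1}\setm r_jK_j$. By Lemma~\ref{lem-insert}
and~\eqref{eq-interior}, we can take $r_j<\frac12$ so small that
\begin{gather*}
\frac{u_j(0)}{u_{j-1}(0)}\le-\beta(1-2^{-j-1}),\qquad
\|u_j-u_{j-1}\|_H\le2^{-j},\\
r_j<\tfrac12|x_i|\quad\text{and}\quad
|u_j(x_i)-u_{j-1}(x_i)|\le2^{-j-3}\qquad\text{for }1\le i<j.
\end{gather*}
We then pick $x_j$ with $0<|x_j|<r_j/2$ and $|u_j(x_j)-u_j(0)|\le\frac18$. Note
that $B(x_j,|x_j|/2)$ meets none of the sets $r_iK_i$. Since
$\prod_{j\ge1}(1-2^{-j-1})\ge\frac12$, we have
$(-1)^ju_j(0)\ge\frac12\beta^j$.

The set $\Om=\bigcap_j\Om_j\setm\{0\}$ is bounded and open. It is connected
because $K_j\ne S$, and $f\in C_0^\infty(\Om)$. The functions $u_j$ converge in
$H$ to some $u$ with $Lu=f$ in $\Om$, and $u\in H_0(\Om)$ by~\eqref{eq-point}.
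By~\eqref{eq-interior}, $u_i(x_j)\to u(x_j)$ as $i\to\infty$, and so
\[
(-1)^ju(x_j)\ge\tfrac12\beta^j-\tfrac14\ge\tfrac14\beta^j.
\]
Thus $0$ is irregular, and $u$ is unbounded near $0$ if $\beta>1$. On the other
hand, $\capp(F_r)\ge\capp(r_jK_j)\ge cr^{n-2s}$ for $r_j\le r\le2r_j$. These
intervals are disjoint, so \eqref{eq-W} holds.
\end{proof}

It remains to evaluate $D$ and $\kappa$.

\begin{proof}[Proof of Corollary~\ref{cor-main}]
(a) Since $\psi$ is concave, $D(n,s)$ is decreasing in $n$ and convex in $s$. It
is also symmetric about $s=n/4$. For $n\le7$ we therefore have
\[
D(n,s)\ge D(7,s)\ge D(7,\tfrac74)=\tfrac25+4\log2-\pi>0.
\]
For $n\ge8$, we have $\kappa(n,2)=4/n\le\frac12$.

(b) The cases in which the criterion holds follow from (a)
and~\eqref{eq-D-easy}. The case $m=2$, $n\ge8$, was just treated. For $m\ge3$ and
$n\ge2m+3$ we have $\kappa(n,m)<\frac12$, as observed in~\cite{Li}. Indeed,
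$\kappa$ is decreasing in $n$, $\kappa(9,3)=\frac{16}{33}$ and
\[
\frac{\kappa(2m+5,m+1)}{\kappa(2m+3,m)}=\frac{4(2m-1)(2m+3)}{(4m+1)(4m+3)}<1.
\]

(c) The first statement follows from~\eqref{eq-D-easy}. By~\eqref{eq-kappa},
$\kappa$ is convex in $s$, so $\{s:\kappa(n,s)\le\frac12\}$ is an interval. By
Stirling's formula, $\kappa(n,1+\eps)\to0$ and
$\kappa(n,\frac n2-1-\eps)\to2^{-1-\eps}<\frac12$ as $n\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} {\sc Adams, D. R. and Hedberg, L. I.},
\emph{Function Spaces and Potential Theory}, Springer, Berlin, 1996.

\bibitem{BBK} {\sc Bj\"orn, A., Bj\"orn, J. and Kim, M.},
Capacities, Wiener criteria and fine continuity for nonlocal nonlinear
equations, Preprint, 2026, arXiv:2608.24418.

\bibitem{Bjo} {\sc Bj\"orn, J.},
Boundary estimates and a Wiener criterion for the fractional Laplacian,
\emph{Proc. Amer. Math. Soc.} {\bf152} (2024), 1053--1065.

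\bibitem{Eil} {\sc Eilertsen, S.},
On weighted positivity and the Wiener regularity of a boundary point for the
fractional Laplacian, \emph{Ark. Mat.} {\bf38} (2000), 53--75.

\bibitem{KLL} {\sc Kim, M., Lee, K.-A. and Lee, S.-C.},
The Wiener criterion for nonlocal Dirichlet problems,
\emph{Comm. Math. Phys.} {\bf400} (2023), 1961--2003.

\bibitem{Lan} {\sc Landkof, N. S.},
\emph{Foundations of Modern Potential Theory}, Springer, New York, 1972.

\bibitem{Li} {\sc Li, H.},
Counterexamples for polyharmonic Dirichlet problems and $m$-harmonic capacity,
Preprint, 2026, arXiv:2611.39554.

\bibitem{Maz02} {\sc Maz$'$ya, V.},
The Wiener test for higher order elliptic equations,
\emph{Duke Math. J.} {\bf115} (2002), 479--512.

\bibitem{SW} {\sc Stein, E. M. and Weiss, G.},
\emph{Introduction to Fourier Analysis on Euclidean Spaces},
Princeton Univ. Press, Princeton, NJ, 1971.

\bibitem{Wie} {\sc Wiener, N.},
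The Dirichlet problem, \emph{J. Math. Phys.} {\bf3} (1924), 127--146.

\end{thebibliography}

\end{document}
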